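# A counterexample to the $C^0$-Flux Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $Ham(M,\omega)$ need not be $C^0$-closed in $Symp_0(M,\omega)$, which disproves the $C^0$-Flux Conjecture of Lalonde, McDuff and Polterovich. In every even dimension at least $34$ we construct a closed symplectic manifold and an element of $Symp_0(M,\omega)$ which is not a Hamiltonian diffeomorphism, although it belongs to the group $Hameo(M,\omega)$ of Oh and Müller. The manifold is homeomorphic to a flat Kähler manifold. The obstruction is a $7$-torsion invariant of its smooth structure.

**Contents**

1. Introduction
2. The smoothing invariant of a topological isotopy
3. An exotic family of symplectic diffeomorphisms
4. A smooth element of $Hameo$ on a flat Kähler manifold
5. The mapping torus and its flux group
6. Remarks and open problems

Appendix: A computation in $K$-theory

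## §1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold. A symplectic isotopy with velocity $Y_s$ has *flux* $\int_0^1[Y_s\rfloor\omega]\,ds\in H^1(M,\mathbb R)$. The fluxes of loops form the *flux group* $\Gamma_\omega$, and by Banyaga [Ba] flux induces an isomorphism
$$Symp_0(M,\omega)/Ham(M,\omega)\cong H^1(M,\mathbb R)/\Gamma_\omega .$$
Ono [On] proved that $\Gamma_\omega$ is discrete, so $Ham(M,\omega)$ is $C^\infty$-closed in $Symp_0(M,\omega)$. The Eliashberg–Gromov rigidity theorem suggests a stronger statement.

**[$C^0$-Flux Conjecture, LMP].** *$Ham(M,\omega)$ is $C^0$-closed in $Symp_0(M,\omega)$.*

Oh and Müller [OM] recall this question when they introduce the following group, which lies between $Ham(M,\omega)$ and its $C^0$-closure.

**Definition 1.1 [OM].** A homeomorphism $h$ belongs to $Hameo(M,\omega)$ if there are smooth Hamiltonians $H_i:[0,1]\times M\to\mathbb R$ such that

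1. $(H_i)$ is Cauchy for the norm $\int_0^1\operatorname{osc}H_t\,dt$,
2. the flows $\phi^t_{H_i}$ and their inverses converge uniformly on $[0,1]\times M$, and
3. $\phi^1_{H_i}\to h$.

The conjecture predicts in particular that $Hameo\cap Symp_0=Ham$. We show that even this weaker prediction fails.

**Theorem I.** *In every even dimension at least $34$ there are a closed symplectic manifold $(M,\omega)$, homeomorphic to a flat Kähler manifold, and $\psi\in Symp_0(M,\omega)$ such that*
$$\psi\in Hameo(M,\omega),\qquad \psi^j\notin Ham(M,\omega)\ \text{ whenever } 7\nmid j .$$
*In particular, the $C^0$-Flux Conjecture is false. Moreover, there is a sequence in $Symp_0(M,\omega)$ which converges uniformly to the identity and has constant nonzero flux in $H^1(M,\mathbb R)/\Gamma_\omega$.*

The manifold $M$ is built from a mapping torus, whose monodromy is given by the next theorem.

**Theorem II.** *In every even dimension at least $32$ there are a closed flat Kähler manifold $N$ and a symplectic diffeomorphism $g\in Hameo(N)$ which is not smoothly isotopic to the identity.*

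Previous work on the conjecture points in the positive direction. Let $\Gamma_{top}\supset\Gamma_\omega$ be the group of fluxes of loops of continuous maps $M\to M$ based at the identity. If an element of $Symp_0$ is a $C^0$-limit of Hamiltonian diffeomorphisms, then its flux lies in the closure of $\Gamma_{top}$. This is due to Lalonde, McDuff and Polterovich [LMP] for Lefschetz manifolds and to Buhovsky [Bu] in general. It proves the conjecture when that closure equals $\Gamma_\omega$. Our example lies in the gap between the two groups. For results separating symplectic mapping classes in the $C^0$-topology, see [Ja], [AMW].

The proof has three steps.

1. Diffeomorphisms of $\mathbb R^{12}$ act on the space of contact elements $\mathbb R^{12}\times S^{11}$. We embed a part of this space in contact $\mathbb R^{23}$ as a neighborhood of a Legendrian sphere with twisted framing. This turns an exotic family of diffeomorphisms into an exotic family of compactly supported symplectic diffeomorphisms of $\mathbb R^{24}$.
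2. We let this family act fiberwise over a flat manifold. Shrinking the fibers shows that the resulting symplectic diffeomorphism $g$ lies in $Hameo$.
3. On the product of the mapping torus of $g$ with a circle, the suspension flow can be closed up by a $C^0$-Hamiltonian perturbation. The smooth structure prevents it from being closed up by a smooth one.

Several of these ideas have earlier sources. The shrinking is the symplectic Alexander trick, as in Bates's observation recalled in [OM, §6]. Symplectic mapping tori were used to study flux groups by Seidel [Se]. Exotic diffeomorphisms enter the study of symplectomorphism groups in [DE] and [CKS], and the latter also uses the relation with loops of contactomorphisms. Work of Eliashberg and Kragh relates families of Legendrians to $h$-cobordism spaces; we do not use it. The use of Morlet's theorem and periodicity to produce exotic families follows [BL] and [CS]. The rigidity argument in §5 is of the kind introduced by Farrell and Jones [FJ1] for exotic tori. No Floer theory is needed.

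**Notations**

1. $I=[0,1]$, and $X_H\rfloor\omega=dH$.
2. $P^m=S^{m-1}\cup_7e^m$ is the mod $7$ Moore space, so that $P^m\wedge S^1=P^{m+1}$.
3. $Y^+$ is the one-point compactification of $Y$. For compact $Y$ this adds a disjoint base point.
4. $Top(m)$ is the group of homeomorphisms of $\mathbb R^m$ fixing $0$. We do not distinguish $O(m)$ from $GL(m,\mathbb R)$.
5. We permute sphere factors of smash products freely. This only affects signs, which play no role.

## §2. The smoothing invariant of a topological isotopy

Let $Top/O$ be the homotopy fiber of $BO\to BTop$. It is an infinite loop space under Whitney sum [BV]. Hence
$$\mathcal S(Y):=[Y,Top/O]$$
is the degree zero part of a cohomology theory, and we also use its relative version.

By Kister's theorem [Ki], microbundles are the same as $Top(m)$-bundles. Two vector bundles $\xi,\xi'$ over $Y$, together with an isomorphism of their underlying microbundles, define an element of $\mathcal S(Y)$. Its image in $\widetilde{KO}(Y)$ is $\xi'-\xi$. If the isomorphism is fiberwise smooth over $Y_0\subset Y$, it deforms there to its linear part and gives an element of $\mathcal S(Y,Y_0)$. These elements add under direct sum and under composition.

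A homeomorphism $h:X\to X'$ of smooth manifolds has a *topological derivative* $Dh:TX\to h^*TX'$. This is the isomorphism of tangent microbundles induced by $h\times h$.

**Definition 2.1.**

1. We write $\gamma(h)\in\mathcal S(X)$ for the class of $Dh$.
2. Let $F=(F_q)_{q\in Q}$ be a smooth family of diffeomorphisms of $X$. A *null-isotopy* of $F$ is a continuous family of homeomorphisms $H_{q,\tau}$, $\tau\in I$, with $H_{q,0}=id$ and $H_{q,1}=F_q$. Suppose that $H_{q,\tau}(x)=x$ for $(q,x)$ outside a closed set $C\subset Q\times X$. We write $\gamma(H)$ for the class of $DH_{q,\tau}$ on $Q\times X\times I$, relative to the complement of $C\times(0,1)$.

**Lemma 2.2.**

1. *$\gamma(h)=0$ if $h$ is a diffeomorphism, and $\gamma(h'h)=\gamma(h)+h^*\gamma(h')$. Topologically pseudo-isotopic homeomorphisms have the same invariant.*
2. *$\gamma(H)$ is unchanged by deformations of $H$ through null-isotopies of smooth families with the same support condition. In particular, it is unchanged by appending a smooth isotopy.*
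3. *$\gamma$ commutes with multiplying $X$ by another manifold and with restricting to an invariant open set. Extension by the identity along an open embedding corresponds to extension by zero.*
4. *$\gamma(H)$ is unchanged if some of the parameters $q$ are regarded as coordinates of the manifold.*

*Proof.* The first three statements follow from the chain rule and homotopy invariance. For a pseudo-isotopy, restrict its invariant to the two ends.

For (4), consider the germ of $(q',x')\mapsto(q',H_{q',\tau}(x'))$ at $(q,x)$. Moving the subscript $q'$ to $q$ along a geodesic deforms it to the germ of $id\times H_{q,\tau}$. ∎

Now let $X=\mathbb R^m$, and let $F$ be compact ly supported in $Q\times\mathbb R^m$. The *Alexander isotopy* $H_{q,\tau}(x)=\tau F_q(x/\tau)$ defines
$$\gamma(F)\in\mathcal S(Q^+\wedge S^m\wedge S^1).$$

**Lemma 2.3.** *Every compactly supported null-isotopy of $F$ has invariant $\gamma(F)$. So does every null-isotopy of $F\times id_{\mathbb R}$ supported in $C\times\mathbb R$, where $C\subset Q\times\mathbb R^m$ is compact.*

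*Proof.* The group of homeomorphisms of a disc fixing the boundary is contractible. So any two compactly supported null-isotopies are homotopic relative to their ends.

For the second statement, the compactification of $D^m\times\mathbb R$ by its two ends is an $(m+1)$-disc. A compact family of homeomorphisms of $D^m\times\mathbb R$ fixing the boundary extends to this disc and fixes its boundary. The same argument therefore applies. ∎

We use the following results of smoothing theory; see [BL] and [KS, Essay V].

**Theorem 2.4 [Morlet; Kirby–Siebenmann].** *Let $m\ge5$. The topological derivative of the Alexander isotopy defines a weak equivalence*
$$Diff_c(\mathbb R^m)\to\Omega^{m+1}\big(Top(m)/O(m)\big).$$
*The map $Top(m)/O(m)\to Top/O$ is $m$-connected.*

**Proposition 2.5.** *There is a map $P^{20}\to Top(12)/O(12)$ whose stable class $\sigma\in\mathcal S(P^{20})$ has nonzero image in $\widetilde{KO}(P^{20})\cong\mathbb Z/7$.*

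*Proof.* Milnor [Mi, §9] showed that $\widetilde{KO}(P^8)\cong\mathbb Z/7$ consists of bundles that are stably trivial as topological microbundles. So a generator lifts to a map $P^8\to Top/O$. By Theorem 2.4 it lifts further to $Top(12)/O(12)$.

Precompose this lift with the Adams map $P^{20}\to P^8$. That map induces an isomorphism in $K$-theory [Ad], and it exists unstably in these dimensions by [CN]. For both Moore spaces, complexification $\widetilde{KO}\to\widetilde K$ is an isomorphism. ∎

The next statement is proved in the Appendix.

**Proposition 2.6.** *Suppose that $\sigma'\in\mathcal S(P^{20})$ has nonzero image in $\widetilde{KO}(P^{20})$. Let $\kappa:S^{23}\to S^{12}$ be a map whose stable class has order divisible by $7$. Then the composite*
$$P^{31}=P^8\wedge S^{23}\xrightarrow{\ id\wedge\kappa\ }P^8\wedge S^{12}=P^{20}\xrightarrow{\ \sigma'\ }Top/O$$
*has order $7$ in $\mathcal S(P^{31})$.*

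Finally we need a symplectic parameter space which detects a Moore space.

**Lemma 2.7.** *In every even dimension at least $8$ there are a closed flat Kähler manifold $Z$ and a map $u:Z\to P^6$ which has a stable section.*

*Proof.* Products with tori reduce the statement to dimension $8$. Let $\zeta=e^{2\pi i/7}$, and embed $\mathbb Z[\zeta]$ as a lattice in $\mathbb C^3$ by $\zeta\mapsto(\zeta,\zeta^2,\zeta^3)$. Multiplication by $\zeta$ is a holomorphic isometry of the quotient torus $T^6$. Put
$$Z=(T^6\times T^2)/(\mathbb Z/7),$$
where the generator acts by $\zeta$ on $T^6$ and by translation by $(1/7,0)$ on $T^2$. This is a flat Kähler manifold.

We have $Z=Z'\times S^1$, where $Z'$ is the mapping torus of $\zeta$ on $T^6$. Poincaré duality gives
$$H^6(Z',\mathbb Z)\cong H_1(Z',\mathbb Z)\cong\mathbb Z\oplus\mathbb Z[\zeta]/(1-\zeta)\cong\mathbb Z\oplus\mathbb Z/7 .$$
Hence some $x\in H^5(Z,\mathbb Z/7)$ has nonzero Bockstein $\beta x\in H^6(Z,\mathbb Z/7)$.

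The stable stems $\pi_i^s$ have no $7$-torsion for $0<i<11$. Thus $\pi_6(P^6)=\pi_7(P^6)=0$, and obstruction theory lifts $x:Z\to K(\mathbb Z/7,5)$ to a map $u:Z\to P^6$.

For the same reason, the Hurewicz map $\pi_6^s(Z;\mathbb Z/7)\to H_6(Z,\mathbb Z/7)$ is onto. So there is a stable map $v:P^6\to Z$ with $v^*\beta x\ne0$. Then $uv$ is a homology isomorphism, and hence a stable equivalence. ∎

We fix $Z$ and $u$ from now on.

## §3. An exotic family of symplectic diffeomorphisms

This section proves the following.

**Theorem 3.1.** *There is a smooth family $G=(G_z)_{z\in Z}$ of symplectic diffeomorphisms of $\mathbb R^{24}$, supported in the open unit ball, such that $\gamma(G)\in\mathcal S(Z^+\wedge S^{25})$ has order $7$.*

Give $\mathbb R^{12}\times S^{11}$ the contact form $\langle v,dx\rangle$, and give $\mathbb R^{23}$ its standard contact form $\alpha$. The sphere $\{0\}\times S^{11}$ is Legendrian.

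Let $B\subset\mathbb R^{12}$ be an open ball about $0$. An open embedding $\iota:B\times S^{11}\to\mathbb R^{23}$ has a Pontryagin–Thom map
$$\kappa_\iota:S^{23}\to(B\times S^{11})^+\to B^+=S^{12}.$$

**Lemma 3.2.** *For a small ball $B$ there is a coorientation-preserving contact embedding $\iota:B\times S^{11}\to\mathbb R^{23}$ such that the stable class of $\kappa_\iota$ has order divisible by $7$.*

*Proof.* By the $h$-principle for Legendrian immersions [EM], every homotopy class of complex trivializations of $TS^{11}\otimes\mathbb C$ is induced by a Legendrian immersion $S^{11}\to\mathbb R^{23}$. These classes form a torsor over $\pi_{11}(U(11))\cong\mathbb Z$. A generic Legendrian immersion is an embedding. By the Legendrian neighborhood theorem it extends to a contact embedding $\iota$.

Along the sphere, $d\iota$ is homotopic to the sum of the chosen trivialization and the Reeb direction. The stable class of $\kappa_\iota$ is, up to sign, the bordism class of $S^{11}$ with the stable framing
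$$d\iota:TS^{11}\oplus\mathbb R^{12}\to\mathbb R^{23}.$$
Changing the trivialization by an element of $\pi_{11}(U)$ changes this bordism class by the image of that element under
$$\pi_{11}(U)\to\pi_{11}(O)\xrightarrow{\ J\ }\pi_{11}^s\cong\mathbb Z/504 .$$
The composite is onto the $7$-primary part [Ad]. So a suitable trivialization gives the required order. ∎

Fix such an $\iota$ and write $\kappa=\kappa_\iota$.

By Theorem 2.4, the map of Proposition 2.5 is adjoint to a based map $P^6\wedge S^1\to Diff_c(\mathbb R^{12})$. Compose it with $u\times id$, approximate it by a smooth family, and conjugate by a dilation. We obtain diffeomorphisms
$$f_{z,r},\qquad z\in Z,\ r\in I,$$
which are supported in a fixed compact subset of $B$ and equal the identity for $r$ near $0$ and $1$. With parameter space $Q=Z\times(0,1)$ we have
$$\gamma(f)=\sigma\circ(u\wedge id)\in\mathcal S(Z^+\wedge S^{14}).\tag{3.1}$$

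The cotangent lift
$$\tilde f(x,p)=\big(f(x),(df_x)^{-T}p\big)$$
induces a contactomorphism $\hat f$ of $\mathbb R^{12}\times S^{11}$. It is compactly supported in $B\times S^{11}$. Extending by the identity, we get loops of compactly supported contactomorphisms of $\mathbb R^{23}$,
$$c_{z,r}=\iota\,\hat f_{z,r}\,\iota^{-1}.$$

**Proposition 3.3.** *We have $\gamma(c)=2\gamma(f)\circ(id\wedge\kappa)$, and this element of $\mathcal S(Z^+\wedge S^{25})$ has order $7$.*

*Proof.* We suppress the parameters $(z,r)$. Let $f_\tau$ be the Alexander isotopy of $f$. By Kister's theorem its topological derivative is represented by a continuous family $L_\tau(x)\in Top(12)$ with $L_0(x)=id$ and $L_1(x)=df_x$. We can take $L_\tau(x)=id$ outside a compact subset of $Q\times B$. Consider the null-isotopy
$$H_\tau(x,p)=\big(f_\tau(x),L_\tau(x)p\big)$$
on $\mathbb R^{12}\times\mathbb R^{12}$.

Along $p=0$, the derivative $DH_\tau$ deforms to $Df_\tau\oplus L_\tau$, as in Lemma 2.2(4). Each summand represents $\gamma(f)$. Scaling $p$ retracts everything onto $p=0$ and respects the support condition. Therefore $\gamma(H)$ is the pull-back of $2\gamma(f)$ under $(x,p)\mapsto x$.

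Append to $H$ the smooth isotopy
$$(x,p)\mapsto\big(f(x),\,df_x(df_x^Tdf_x)^{-\nu}p\big),\qquad \nu\in I .$$
This gives a null-isotopy of $\tilde f$ with the same invariant. It preserves the set $p\ne0$, to which we now restrict.

In the coordinates $p=e^\rho v$, the map $\tilde f$ has the form $(\hat f(x,v),\rho+w(x,v))$. Append the smooth isotopy which scales $w$ to zero. The result is a null-isotopy of $\hat f\times id_{\mathbb R}$, supported in the product of $\mathbb R$ with a compact subset of $Q\times B\times S^{11}$. Its invariant is still the pull-back of $2\gamma(f)$.

Transport this null-isotopy by $\iota\times id_{\mathbb R}$ and extend it by the identity. By Lemma 2.3, its invariant is $\gamma(c)$. By Lemma 2.2(3), its invariant is the extension by zero of the pull-back of $2\gamma(f)$, which is $2\gamma(f)\circ(id\wedge\kappa)$. This proves the formula.

By (3.1), $\gamma(c)$ is the pull-back under $u\wedge id$ of
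$$2\sigma\circ(id\wedge\kappa)\in\mathcal S(P^{31}).$$
That element has order $7$ by Proposition 2.6. The pull-back is injective because $u$ has a stable section. ∎

*Proof of Theorem 3.1.* The symplectization $(\mathbb R^{23}\times\mathbb R,d(e^\rho\alpha))$ is symplectomorphic to an open half-space of $\mathbb R^{24}$. Let $V_{z,r}$ be the contact vector field generating the loop $r\mapsto c_{z,r}$. The lift of this loop to the symplectization is generated by a homogeneous Hamiltonian $E_{z,r}$, whose vector field has the form
$$V_{z,r}+a_{z,r}(y)\,\partial_\rho,\qquad y\in\mathbb R^{23}.$$

Choose $\chi:\mathbb R\to I$ equal to $0$ for $\rho\le0$ and to $1$ for $\rho\ge1$. Let $G_z$ be the time-one map of the Hamiltonian $\chi(\rho)E_{z,r}$, with $r$ as time. It is the identity for $\rho\le0$ and for $y$ outside a compact set. It is also the identity for large $\rho$, because trajectories starting there stay in $\rho\ge1$ and follow the lifted loop. Thus $G_z$ is compactly supported.

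To compute $\gamma(G)$, write the vector field of $\chi E$ as
$$\chi V+\chi a\,\partial_\rho+E\,X_\chi .$$
First scale the last term to zero, and then scale the second term to zero. The time-one maps stay compactly supported throughout. Indeed, $X_\chi$ vanishes for $\rho\ge1$. Also, the integral of $a$ along an orbit of the loop vanishes, since up to sign it is the logarithm of the conformal factor of $c_{z,1}=id$.

We arrive at the family
$$(y,\rho)\mapsto\big(\Phi^1_{z,\chi(\rho)}(y),\rho\big),$$
where $r\mapsto\Phi^r_{z,\mu}$ is the flow of $\mu V_{z,r}$. The square $(\mu,r)\mapsto\Phi^r_{z,\mu}$ is the identity on the sides $\mu=0$ and $r=0$. So the loops $\mu\mapsto\Phi^1_{z,\mu}$ and $r\mapsto\Phi^r_{z,1}=c_{z,r}$ are homotopic, smoothly in $z$.

Lemmas 2.2(4) and 2.3 now give $\gamma(G)=\pm\gamma(c)$, which has order $7$. Conjugation by a dilation moves all supports into the unit ball. ∎

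## §4. A smooth element of $Hameo$ on a flat Kähler manifold

Put $N=Z\times T^{24}$, with the product form $\omega_N=\omega_Z+\omega_0$. Let $D\subset\mathbb R^{24}$ be the open unit ball. For $\epsilon<1/2$ we regard $\epsilon D$ as a subset of $T^{24}=\mathbb R^{24}/\mathbb Z^{24}$.

**Proposition 4.1.** *There are $\epsilon_0>0$ and symplectic diffeomorphisms $g_\epsilon$ of $N$, for $0\le\epsilon\le\epsilon_0$, with the following properties.*

1. *$g_0=id$, and $\epsilon\mapsto g_\epsilon$ is continuous in $Homeo(N)$.*
2. *For $\epsilon>0$ the path is smooth and is generated by Hamiltonians $K_\epsilon$ with $\max|K_\epsilon|=O(\epsilon)$.*
3. *Regard the path as a null-isotopy of $g:=g_{\epsilon_0}$. The image $\gamma_N\in\mathcal S(N\times S^1)$ of its invariant has order $7$.*

*Proof.* Let $F(z,x)=(z,G_z(x))$, and let $\lambda_0$ be a primitive of $\omega_0$ on $\mathbb R^{24}$. The one-form $F^*\lambda_0-\lambda_0$ is compactly supported in $Z\times D$ and closed on each fiber. Subtract the differential of its compactly supported fiberwise primitive. This gives a one-form $\eta$, compactly supported in $Z\times D$ and vanishing on vertical vectors, with
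$$F^*\omega_0=\omega_0+d\eta .$$

For $s\in I$ put
$$\Omega_{\epsilon,s}=\omega_Z+\epsilon^2(\omega_0+s\,d\eta).$$
Split Moser's equation $Y\rfloor\Omega_{\epsilon,s}=-\epsilon^2\eta$ into vertical and horizontal parts, and divide the vertical part by $\epsilon^2$. It becomes
$$Y^v\rfloor\omega_0+s(Y^h\rfloor d\eta)^v=0,\qquad Y^h\rfloor\omega_Z+\epsilon^2s(Y\rfloor d\eta)^h=-\epsilon^2\eta .$$

This linear system depends smoothly on $\epsilon$. At $\epsilon=0$ it is triangular and invertible. For some $\epsilon_0<1/2$ it therefore has a unique solution $Y_{\epsilon,s}$, smooth in $\epsilon\in[0,\epsilon_0]$. The solution is supported in the support of $\eta$ and vanishes for $\epsilon=0$. Its flow $m_{\epsilon,s}$ satisfies $m_{\epsilon,s}^*\Omega_{\epsilon,s}=\Omega_{\epsilon,0}$.

Since $F^*\Omega_{\epsilon,0}=\Omega_{\epsilon,1}$, the map $F\circ m_{\epsilon,1}$ preserves $\Omega_{\epsilon,0}$. With $\delta_\epsilon(z,x)=(z,\epsilon x)$, define
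$$g_\epsilon=\delta_\epsilon\circ F\circ m_{\epsilon,1}\circ\delta_\epsilon^{-1}\qquad(\epsilon>0).$$
This map preserves $\omega_Z+\omega_0$ and is supported in $Z\times\epsilon D$. It extends by the identity to $N$.

Write $F\circ m_{\epsilon,1}=(a_\epsilon,b_\epsilon)$. These maps are smooth in $\epsilon\in[0,\epsilon_0]$, we have $a_0(z,x)=z$, and
$$g_\epsilon(z,x)=\big(a_\epsilon(z,x/\epsilon),\ \epsilon\,b_\epsilon(z,x/\epsilon)\big).\tag{4.1}$$
Thus $g_\epsilon$ moves points by $O(\epsilon)$, which proves (1).

Since $H^1_c(Z\times\mathbb R^{24},\mathbb R)=0$, the path is generated for $\epsilon>0$ by compactly supported Hamiltonians $K_\epsilon$. They vanish outside $Z\times\epsilon D$. By (4.1), the vertical component of $\partial_\epsilon g_\epsilon$ is bounded independently of $\epsilon$. Hence the vertical derivative of $K_\epsilon$ is uniformly bounded. Integrating it along a segment in the fiber proves (2).

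For (3), replace $m_{\epsilon,1}$ by $m_{\epsilon,s}$ and let $s$ decrease to $0$. This deforms our null-isotopy to the fiberwise Alexander isotopy of a rescaling of $G$. By Lemma 2.2, $\gamma_N$ is the pull-back of $\gamma(G)$ under the collapse map
$$Z\times T^{24}\times S^1\to Z^+\wedge S^{25}.$$
The top cell of a torus splits off stably, so this pull-back is injective. Now apply Theorem 3.1. ∎

**Corollary 4.2.** *There are smooth Hamiltonians $H_i$ on $I\times N$, vanishing for $t$ near $0$ and $1$, such that the $H_i$ converge uniformly, their flows $\phi_i^t$ and the inverse flows converge uniformly, and $\phi_i^1\to g$. In particular, $g\in Hameo(N)$.*

*Proof.* Choose a smooth function $\nu:I\to I$ equal to $0$ near $0$ and to $1$ near $1$. Put
$$\epsilon_i(t)=\epsilon_0\Big(\tfrac1i+\big(1-\tfrac1i\big)\nu(t)\Big),\qquad H_i(t,\cdot)=\epsilon_i'(t)K_{\epsilon_i(t)} .$$
The flow of $H_i$ is $\phi_i^t=g_{\epsilon_i(t)}\circ g_{\epsilon_0/i}^{-1}$.

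Set $K_0=0$. By Proposition 4.1, both $K_\epsilon$ and $g_\epsilon^{\pm1}$ depend continuously on $\epsilon\in[0,\epsilon_0]$ in the uniform topology. All the assertions follow. ∎

We denote the limiting isotopy by $g^t=g_{\epsilon_0\nu(t)}$.

## §5. The mapping torus and its flux group

Define
$$M=\big(N\times I\times\mathbb R/\mathbb Z\big)\big/\,(g(x),1,\theta)\sim(x,0,\theta),\qquad \omega=\omega_N+dt\wedge d\theta .$$
The vector field $\partial_t$ is symplectic, with $\partial_t\rfloor\omega=d\theta$. Let $\psi^s$ be its flow, and put $\psi=\psi^1\in Symp_0(M,\omega)$.

**Proposition 5.1.** *We have $\psi\in Hameo(M,\omega)$. Moreover, there are symplectic isotopies of flux $[d\theta]$ whose time-one maps converge uniformly to the identity.*

*Proof.* The Hamiltonians of Corollary 4.2 vanish near $t=0,1$. They therefore define smooth functions $F_i(x,t,\theta)=H_i(t,x)$ on $M$, which converge uniformly. Let $\chi_i^s$ be the flow of the symplectic vector field dual to $d\theta+dF_i$, namely
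$$\partial_t+X_{H_i(t,\cdot)}-(\partial_tH_i)\,\partial_\theta .$$
This isotopy has flux $[d\theta]$, and it preserves the circle-valued function $\theta+F_i$. When $t$ and $t+s$ lie in $I$, it is given by
$$\chi_i^s(x,t,\theta)=\big(x',\,t+s,\,\theta+H_i(t,x)-H_i(t+s,x')\big),\qquad x'=\phi_i^{t+s}(\phi_i^t)^{-1}(x).$$
On passing $t=1$ one applies $g^{-1}$. By Corollary 4.2, the maps $\chi_i^s$ converge uniformly on $M$, uniformly for $|s|\le1$.

For $s=1$ we obtain
$$\chi_i^1(x,t,\theta)=\big(x'',\,t,\,\theta+H_i(t,x)-H_i(t,x'')\big),\qquad x''=\phi_i^t\,g^{-1}\phi_i^1\,(\phi_i^t)^{-1}(x).$$
We have $g^{-1}\phi_i^1\to id$, and the families $\phi_i^t$ and $H_i$ are equicontinuous. Hence $\chi_i^1\to id$ uniformly, which proves the second assertion.

The isotopy $s\mapsto\psi^{-s}\chi_i^s$ is Hamiltonian, generated by $F_i\circ\psi^s$. These Hamiltonians converge uniformly. So do the isotopies and their inverses, and the time-one maps converge to $\psi^{-1}$. Thus $\psi^{-1}\in Hameo(M,\omega)$. Since $Hameo(M,\omega)$ is a group [OM], it also contains $\psi$. ∎

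All orbits of a loop in $Diff(M)$ based at the identity are homotopic. We call their common degree under $t:M\to\mathbb R/\mathbb Z$ the *degree* of the loop. To restrict the possible degrees, we use topological rigidity.

**Theorem 5.2 [FH], [FJ2].** *Let $X$ be a closed flat manifold of dimension at least $5$. A homotopy equivalence $X\times I\to X\times I$ which restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism. In particular, homotopic homeomorphisms of $X$ are topologically pseudo-isotopic.*

**Proposition 5.3.** *The degree of every smooth loop in $Diff(M)$ is divisible by $7$.*

*Proof.* Let $X=N\times T^2$, a flat Kähler manifold. The formula
$$h(x,t,\theta)=(g^t(x),t,\theta)$$
defines a homeomorphism $h:X\to M$. By Lemma 2.2(4), $\gamma(h)$ is the pull-back of $\gamma_N$ under $(x,t,\theta)\mapsto(x,t)$. In particular, $\gamma(h)$ vanishes on $N\times\{(0,0)\}$.

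Let $\Phi_s$, $s\in\mathbb R/\mathbb Z$, be a smooth loop of degree $j$ with $\Phi_0=id$. Its orbits define a central element $w$ of $\pi_1(M)\cong\pi_1(X)$. A central element of a Bieberbach group is a translation whose vector is fixed by the holonomy. Hence translation by $sw$ is a loop of isometries of $X$. Write $w=(w_N,j,l)$ according to the product $X=N\times T^2$.

Consider the diffeomorphisms
$$\Phi(y,s)=(\Phi_s(y),s)\ \text{ of } M\times S^1,\qquad R(y,s)=(y+sw,s)\ \text{ of } X\times S^1 .$$
Put $h'=h\times id_{S^1}$ and $k=h'^{-1}\Phi h'$. The homeomorphisms $k$ and $R$ induce the same automorphism of the fundamental group. They are homotopic, since $X\times S^1$ is aspherical. Theorem 5.2 and Lemma 2.2(1) give $\gamma(k)=\gamma(R)=0$. Applying the chain rule to $\Phi h'=h'k$, we find
$$\gamma(h')=R^*\gamma(h').\tag{5.1}$$

Restrict (5.1) to $N\times\{(0,0)\}\times S^1$. The class $\gamma(h')$ is pulled back from $\gamma(h)$, so the left side vanishes there. The right side is the pull-back of $\gamma_N$ under
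$$N\times S^1\to N\times S^1,\qquad(x,s)\mapsto(x+sw_N,\,js).$$
This map is a diffeomorphism followed by $(x,s)\mapsto(x,js)$. The latter multiplies $\gamma_N$ by $j$, because $\gamma_N$ is pulled back from $N^+\wedge S^1$. Hence $j\gamma_N=0$, and Proposition 4.1(3) gives $7\mid j$. ∎

*Proof of Theorem I.* The dimension of $M$ is $\dim Z+26$, which takes every even value at least $34$. We have seen that $M$ is homeomorphic to $N\times T^2$. By Proposition 5.1, it remains to show that $\psi^j\in Ham(M,\omega)$ implies $7\mid j$.

Let $\dim M=2n$. Assign to a symplectic isotopy with velocity $Y_s$ the number
$$\Big(\int_M\omega^n\Big)^{-1}\int_0^1\!\!\int_M dt(Y_s)\,\omega^n\,ds .$$
This number is additive under concatenation, and for a loop it equals the degree. It equals $j$ for the isotopy $s\mapsto\psi^{js}$. It vanishes for a Hamiltonian isotopy, because
$$dt(X_H)\,\omega^n=n\,dt\wedge dH\wedge\omega^{n-1}$$
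is exact.

If $\psi^j$ is Hamiltonian, follow $s\mapsto\psi^{js}$ by a Hamiltonian path back to the identity. After smoothing, this is a loop of degree $j$. Proposition 5.3 gives $7\mid j$.

In particular $[d\theta]\notin\Gamma_\omega$. So the maps $\chi_i^1$ have constant nonzero flux in $H^1(M,\mathbb R)/\Gamma_\omega$, although they converge uniformly to the identity. ∎

*Proof of Theorem II.* By Corollary 4.2, $g\in Hameo(N)$. If $g$ were smoothly isotopic to the identity, then $M\to T^2$ would be a smoothly trivial bundle. Rotation in $t$ would then give a loop of degree $1$, contradicting Proposition 5.3. ∎

## §6. Remarks and open problems

**Remark 6.1.** The flows $\chi_i^s$ converge to a circle action on $M$ by symplectic homeomorphisms, and this action has degree $1$. The class $[d\theta]$ is thus realized by a loop of homeomorphisms but not by a loop of symplectic diffeomorphisms. This is how the example is consistent with [LMP] and [Bu].

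**Remark 6.2.** The prime $7$ enters through the factor $2^3-1$ in the Hirzebruch class $L_2$, which is the source of Milnor's example. The dimension $34$ results from the choices made in §§2–3, and we do not claim that it is minimal.

**Problems.**

1. What is the least dimension in which the $C^0$-Flux Conjecture fails?
2. Does $Ham(M,\omega)$ always have finite index in its $C^0$-closure inside $Symp_0(M,\omega)$?
3. Is there a counterexample which is itself a Kähler manifold?

## Appendix: A computation in $K$-theory

We prove Proposition 2.6 using Sullivan's orientation; see [Su, Chapter 6] and [MM, Chapter 5]. It applies to topological bundles because $BPL\to BTop$ is an equivalence away from $2$ [KS].

**Theorem A.1 [Sullivan].** *Oriented topological bundles have a natural multiplicative Thom class $\Delta$ in $KO[1/2]$. For a vector bundle $\xi$, the Chern character of its complexification is $L(\xi)^{-1}U$, where $L$ is the Hirzebruch class and $U$ is the cohomology Thom class.*

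Conventions for $L$ which differ by powers of $2$ correspond to applying a power of the Adams operation $\Psi^2$. This operation is invertible away from $2$, so the choice does not matter.

For a bundle $\xi$ of rank $4m$ over $Y$, define $\Theta(\xi)\in K(Y)[1/2]$ by
$$\Psi^2\Delta=2^{2m}\,\Theta(\xi)\,\Delta .$$
The class $\Theta(\xi)$ is natural and depends only on the stable topological class of $\xi$. It equals $1$ on trivial bundles.

Expanding $\log(x/\tanh x)$ gives, for vector bundles,
$$\log L(\xi)=\sum_{j\ge1}2^{2j}(2^{2j-1}-1)\frac{B_{2j}}{2j}\,ch_{2j}(\xi\otimes\mathbb C),$$
where $B_{2j}$ are the Bernoulli numbers and $ch_{2j}\in H^{4j}$. Since $\Psi^2$ acts on $H^{4j}$ by $2^{2j}$, we get
$$\log ch\,\Theta(\xi)=-\sum_{j\ge1}d_j\,ch_{2j}(\xi\otimes\mathbb C),\qquad d_j=(2^{2j}-1)\,2^{2j}\,(2^{2j-1}-1)\frac{B_{2j}}{2j}.\tag{A.1}$$
From $B_{10}=5/66$ and $B_{16}=-3617/510$ we compute
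$$d_5=7\cdot2^8\cdot31\cdot73,\qquad d_8=-7\cdot2^{11}\cdot257\cdot3617\cdot4681 .$$
Consequently
$$d_5/7\equiv1,\qquad d_8/7\equiv4\pmod 7.\tag{A.2}$$

*Proof of Proposition 2.6.* The identity map of $P^{31}$ has order $7$, so it suffices to show that the composite is essential. Suppose it is not. Then $\sigma'$ extends over the mapping cone
$$C=P^8\wedge C_\kappa,\qquad C_\kappa=S^{12}\cup_\kappa e^{24}.$$

Collapsing the bottom cell of $P^8$ gives a map $\pi:C\to C'=S^8\wedge C_\kappa$. The reduced cells of $C'$ have dimensions $20$ and $32$. The groups $\pi_{19}$ and $\pi_{31}$ of both $BO$ and $BU$ vanish. Therefore $\pi^*$ induces isomorphisms
$$\widetilde{KO}(C')/7\cong\widetilde{KO}(C),\qquad\widetilde K(C')/7\cong\widetilde K(C).$$
The extension of $\sigma'$ thus provides a stable vector bundle $W$ over $C'$ such that $\pi^*W$ is topologically trivial. By the hypothesis on $\sigma'$, the restriction of $W$ to $S^{20}$ is not divisible by $7$.

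Let $y_{20},y_{32}$ be generators of the reduced integral cohomology of $C'$. The group $\widetilde K(C')$ has a basis $a,b$ with
$$ch\,a=y_{20}+e\,y_{32},\qquad ch\,b=y_{32},$$
where $e\in\mathbb Q$ represents the complex $e$-invariant of $\kappa$. This invariant is injective on the $7$-primary part $\mathbb Z/7$ of $\pi_{11}^s$ [Ad]. Hence $7e$ is a unit in $\mathbb Z_{(7)}$.

Write the reduced class of $W\otimes\mathbb C$ as $ma+m'b$. Then $7\nmid m$. Products vanish on the suspension $C'$, and $ch$ is injective on $\widetilde K(C')[1/2]$. So (A.1) gives
$$1-\Theta(W)=d_5m\,a+\big((d_8-d_5)\,e\,m+d_8m'\big)\,b .$$
By (A.2), the coefficient of $b$ is a unit in $\mathbb Z_{(7)}$. It follows that
$$\Theta(\pi^*W)=\pi^*\Theta(W)\ne1 .$$
This contradicts the topological triviality of $\pi^*W$. ∎
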